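\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\newtheorem*{example*}{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\OO}{\mathcal{O}}
\DeclareMathOperator{\SO}{SO}

\begin{document}

\title{The degree of the volume polynomial of a polyhedron}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The volume of a polyhedron with triangular faces is a root of a monic polynomial whose coefficients are polynomials in the squared edge lengths. For a triangulated sphere with $n$ vertices, the least degree of such a polynomial is $2^{n-3}s$, where $s$ is the number of Schnyder woods of the triangulation. This answers a question of Sabitov. The same number counts the complex polyhedra with generic prescribed edge lengths.

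The count comes from a coloring argument, which also shows that the squared diagonals are integral over the squared edge lengths once certain explicit polynomials are inverted. We also prove Sabitov's conjecture that the volume of a nondegenerate infinitesimally flexible polyhedron is a multiple root of its volume polynomial.
\end{abstract}

\maketitle

\section{Introduction}

This paper determines the degree of the equation that relates the volume of a polyhedron to its edge lengths. A \emph{surface} is a simplicial complex $T$ homeomorphic to a closed connected oriented $2$-manifold. A \emph{realization} of $T$ assigns a point $p_v\in\C^3$ to each vertex $v$. Its squared edge lengths and its volume are
$$
\lambda_{uv}=(p_u-p_v)\cdot(p_u-p_v),\qquad V=\frac16\sum_{uvw}\det(p_u,p_v,p_w),
$$
where the dot product is bilinear and the sum is over the oriented faces. Sabitov \cite{sabitov} proved that $V$ is integral over $\Q[\lambda]$. When $T$ is a sphere the $\lambda_e$ are algebraically independent \cite{gluck}, so the relations between $\lambda$ and $V$ are the multiples of one irreducible polynomial $S_T(\lambda,V)$, monic in $V$. This is the \emph{volume polynomial} of $T$ \cite{canonical}.

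Let $T$ be a sphere and fix a face $\Delta$. Write $s(T)$ for the number of ways to direct the edges outside $\Delta$ so that exactly three edges leave each vertex outside $\Delta$. These orientations are in bijection with the Schnyder woods of $T$; see \cite{FZ}.

\begin{thm}\label{degree}
If $T$ is a sphere with $n$ vertices, then $S_T$ has degree $2^{n-3}s(T)$ in $V$.
\end{thm}

For a cycle $C$ of $T$ with edge lengths $\ell_1,\dots,\ell_k$, put
$$
\Theta_C=\prod(\ell_1\pm\ell_2\pm\dots\pm\ell_k),
$$
the product being over all choices of signs. This is an integer polynomial in the $\lambda_e$. For a triangle it is $-16$ times the squared area. Let $\Theta_T$ be the product of the $\Theta_C$ over all induced cycles that do not bound a face. A \emph{motion} is a map $x\mapsto gx+\tau$ with $g\in\SO_3(\C)$, and two realizations are \emph{congruent} if they differ by a motion. In particular we do not identify mirror images.

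\begin{thm}\label{count}
Let $T$ be a sphere with $n$ vertices, and prescribe numbers $\lambda_e\in\C$ for which $\Theta_T\Theta_\Delta\ne0$. Then there are exactly $2^{n-3}s(T)$ congruence classes of realizations with these squared lengths, counted with multiplicity. If the $\lambda_e$ are algebraically independent over $\Q$, every multiplicity is $1$.
\end{thm}

\begin{thm}\label{integral}
If $T$ is a sphere, then the squared distance between any two vertices is integral over $\Z[\lambda,1/\Theta_T]$.
\end{thm}

Finding the degree of $S_T$ is a problem of Sabitov; see the survey \cite{survey}. The degree is $2$ for the tetrahedron and $16$ for the octahedron \cite{octahedron}, and Fedorchuk and Pak \cite{FP} proved the general upper bound $2^{3n-6}$. Corollary \ref{genus} below extends Theorem \ref{degree} by giving the algebraic degree of the volume in every genus.

Bartzos, Emiris and Schicho \cite{BES} showed that $2^{n-3}s(T)$ is a multihomogeneous B\'ezout number for the edge equations, and hence an upper bound for the generic number of realizations. Their computations indicated that this bound is always attained, and Theorem \ref{count} confirms it. The best earlier lower bound we know that holds for all spheres is $2^{n-3}$ \cite{DNS}. Theorem \ref{count} also produces minimally rigid graphs with $\Omega(4.74^n)$ realizations in $\C^3$. For comparison, the construction of \cite{GKT}, which glues together small graphs found by computer, gives about $3.07^n$.

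The proof of Theorem \ref{degree} also settles a conjecture of Sabitov about the roots of $S_T$; see again \cite{survey}. An \emph{infinitesimal flex} of $p$ is a family of vectors $y_v$ with $(p_u-p_v)\cdot(y_u-y_v)=0$ for every edge $uv$. It is \emph{trivial} if it has the form $y_v=\omega\times p_v+\tau$. Call $p$ \emph{nondegenerate} if its vertices are distinct, its faces have nonzero area, and no cycle of $T$ is mapped into a line. Every embedded polyhedron in $\R^3$ is nondegenerate.

\begin{thm}\label{multiple}
Let $T$ be a surface of any genus, and let $F(\lambda,V)$ be a polynomial that vanishes on all realizations of $T$. If $p$ is nondegenerate and has a nontrivial infinitesimal flex, then $V(p)$ is a multiple root of $F(\lambda(p),\,\cdot\,)$.
\end{thm}

\begin{remark}
For real polyhedra Theorem \ref{count} gives only an upper bound. We do not know whether the lengths can always be chosen so that all the realizations are real.
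\end{remark}

We follow the method by which Abrams and Pommersheim \cite{AP}, building on Monsky \cite{monsky}, proved that the area relations of a dissected parallelogram are monic. Integrality is tested one valuation at a time, each valuation colors the vertices, and a bad valuation is excluded by an argument of Sperner type. Valuations were first applied to polyhedra by Connelly, Sabitov and Walz \cite{CSW}. The coloring we need is essentially the one used by Gallet, Grasegger, Legersk\'y and Schicho \cite{GGLS} to find a cycle with $\Theta_C=0$ in every flexible polyhedron. To pass from realizations to volumes we use two classical facts, the correspondence between isometric pairs and infinitesimal flexes, and the projective invariance of the latter, due to Darboux and Sauer; see \cite{izmestiev}.

\section{Integrality for Diagonals}

This section contains the coloring argument and the proof of Theorem \ref{integral}. The argument is carried out over an arbitrary algebraically closed field $k$, because we will apply it both to residue fields of valuations and to $\C$.

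Let $q$ be a quadratic form on $k^3$ equivalent to $x_1x_2+x_3^2$, and put $\beta(x,x')=q(x+x')-q(x)-q(x')$. Consider the quadric
$$
X=\{[h:x:r]\in\mathbb P^4 \mid hr=q(x)\}.
$$
Its points with $h\ne0$ are called \emph{finite}. They have the form $[1:p:q(p)]$, and we identify them with the points $p\in k^3$. The remaining points are \emph{infinite}. On $X\times X$ the equation $q(p_u-p_v)=\lambda_{uv}$ becomes bilinear:
\begin{equation}\label{edge}
h_ur_v+h_vr_u-\beta(x_u,x_v)=\lambda_{uv}h_uh_v .
\end{equation}
The next lemma is modeled on \cite{GGLS}, where the configuration is a limit of a flexible polyhedron. We need it for every solution of \eqref{edge}.

\begin{lem}\label{coloring}
Let $T$ be a sphere and let $\lambda_e\in k$. Suppose the vertices of $T$ are placed in $X$ so that \eqref{edge} holds for every edge, the vertices of the face $\Delta$ are finite, and some vertex is infinite. Then $\Theta_T\Theta_\Delta=0$ in $k$.
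\end{lem}

\begin{proof}
Give all the finite vertices one color, and color each infinite vertex by its position in $X$. We claim that no face has three colors.

If an infinite vertex $[0:x:r]$ is adjacent to a finite vertex $p$, then \eqref{edge} says that
\begin{equation}\label{plane}
\beta(x,p)=r .
\end{equation}
In particular $x\neq0$. Suppose that $[0:x':r']$ is the third vertex of a face containing these two. Then $q(x)=q(x')=0$, and $\beta(x,x')=0$ by \eqref{edge}, so $q$ vanishes on the span of $x$ and $x'$. Since $q$ has no linear factor, $x'=cx$ for some $c$, and then $r'=cr$ by \eqref{plane}. Thus the two infinite vertices coincide. This proves the claim for every face with a finite vertex, which is the only case that we use or assert.

Let $A$ be the set of vertices that can be reached from $\Delta$ by paths through finite vertices. As in the usual proof of Sperner's Lemma, call an edge a \emph{door} if exactly one of its ends lies in $A$. The other end is then infinite. There is at least one door, and every face has either no doors or two. Joining the midpoints of the two doors in each such face produces disjoint simple closed curves. Let $\gamma$ be one of them.

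Successive doors along $\gamma$ share either their infinite end or their finite end. By the claim, their infinite ends have the same color in both cases. So all the infinite ends along $\gamma$ are at one point $[0:x:r]$, and the set $U$ of finite ends along $\gamma$ satisfies \eqref{plane}.

We next find a cycle in $U$. Let $y$ be the infinite end of a door on $\gamma$, and let $o$ be an interior point of $\Delta$. One can travel from $o$ through $A$ and then along this door to $y$, crossing $\gamma$ exactly once. Hence $\gamma$ is nonzero in $H_1(T\setminus\{o,y\};\Z/2)$. Pushing $\gamma$ toward the finite vertices in each face deforms it, away from $o$ and $y$, into a closed walk with vertices in $U$. Let $C$ be a shortest closed walk in $U$ that is nonzero in this homology group. A repeated vertex or a chord would split $C$ into two shorter closed walks, so $C$ is an induced cycle. If $C$ bounds a face, then the interior of that face contains $o$ or $y$, and so the face is $\Delta$. Therefore $\Theta_C$ divides $\Theta_T\Theta_\Delta$.

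It remains to see that $\Theta_C=0$. The linear form $\beta(x,\cdot)$ is nonzero. Indeed $\beta$ is nondegenerate unless $k$ has characteristic $2$, and in that case its radical is the $x_3$-axis, on which $q$ has no nontrivial zero. So the kernel $H$ of $\beta(x,\cdot)$ is a plane containing $x$. The restriction of $q$ to $H$ descends to the line $H/kx$, and is thus the square of a linear form $\mu$. The edge vectors of $C$ lie in $H$ and add up to zero. Their images under $\mu$ are square roots of the corresponding $\lambda_e$, and they also add up to zero.
\end{proof}

We now deduce Theorem \ref{integral}.

\begin{proof}
Treat the coordinates of the $p_v$ as indeterminates, and let $K$ be an algebraic closure of the field they generate over $\Q$. Let $D$ be the squared distance between two vertices. We first show that $D$ is integral over $R_\Delta=\Z[\lambda,1/(\Theta_T\Theta_\Delta)]$. By \cite[5.22]{AM} it suffices to show that $D$ lies in every valuation ring $\OO$ of $K$ containing $R_\Delta$. The residue field $k$ of $\OO$ is algebraically closed.

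Move the origin to a vertex of $\Delta$, and use as a basis of $K^3$ the two edge vectors of $\Delta$ at that vertex and a unit normal. If $\lambda_1,\lambda_2,\lambda_3$ are the squared sides of $\Delta$, squared length is now given by
$$
q(x)=\lambda_1x_1^2+(\lambda_1+\lambda_2-\lambda_3)x_1x_2+\lambda_2x_2^2+x_3^2 .
$$
The binary form in $x_1,x_2$ has discriminant $\Theta_\Delta$, a unit of $\OO$. Over $k$ it therefore splits into independent linear factors, and $q$ becomes equivalent to $x_1x_2+x_3^2$.

Rescale each vector $(1,p_v,q(p_v))$ so that its entries lie in $\OO$ and one is a unit, and reduce it to $k$. This gives a solution of \eqref{edge} over $k$, in which $v$ is finite exactly when $p_v\in\OO^3$. The vertices of $\Delta$ are finite and $\Theta_T\Theta_\Delta\neq0$ in $k$. By Lemma \ref{coloring} all vertices are finite, so $D\in\OO$.

Since $\Z[\lambda]$ is a polynomial ring, $R_\Delta$ is a UFD, and the monic minimal polynomial of $D$ over $\Q(\lambda)$ has coefficients in $R_\Delta$. The same holds for any other face $\Delta'$. As $\Theta_\Delta$ and $\Theta_{\Delta'}$ are coprime in $\Z[\lambda]$, the coefficients lie in $R_\Delta\cap R_{\Delta'}=\Z[\lambda,1/\Theta_T]$.
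\end{proof}

Each $\Theta_C$ is irreducible in $\Z[\lambda]$, because it is monic in $\ell_1^2$ and the sign changes of the $\ell_i$ permute its linear factors transitively, up to sign. So the proof gives the following form of monicity.

\begin{cor}
In the irreducible integer polynomial relating a squared diagonal $D$ to the $\lambda_e$, the coefficient of the highest power of $D$ is, up to sign, a product of powers of polynomials $\Theta_C$, where $C$ runs over induced cycles that do not bound a face.
\end{cor}

\section{The Length Map for Spheres}

Lemma \ref{coloring} says that the edge equations have no solutions at infinity when $\Theta_T\Theta_\Delta\ne0$. We use this to show that the B\'ezout number of \cite{BES} is exact.

Note first that two triangles in $\C^3$ with the same squared sides and nonzero area differ by a unique motion. Indeed, the edge vectors $e,f$ of such a triangle extend to a basis $e,f,e\times f$ whose Gram matrix and determinant depend only on the squared sides. So we may fix the position of $\Delta$, and each congruence class then has one representative with $\Delta$ in that position. Its \emph{multiplicity} is its multiplicity as a solution of the remaining $3n-9$ edge equations in the remaining $3n-9$ coordinates.

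Here is the proof of Theorem \ref{count}.

\begin{proof}
Take $k=\C$ and $q(x)=x\cdot x$. The equations \eqref{edge} for the edges outside $\Delta$ define a closed subscheme $Y$ of the smooth projective variety $X^{n-3}$, which has dimension $3n-9$. By Lemma \ref{coloring}, $Y$ lies in the affine part $(\C^3)^{n-3}$. Being both projective and affine, $Y$ is finite.

Let $H_v$ be the hyperplane class of the factor belonging to $v$, and put $H_v=0$ for $v\in\Delta$. The equation of the edge $uv$ is a section of a line bundle of class $H_u+H_v$. Since $Y$ is finite, its length is the degree of
$$
\prod_{uv\not\subset\Delta}(H_u+H_v);
$$
see \cite[Proposition 14.1]{fulton}. A term in the expansion of this product selects one end of each edge, and we direct the edge away from that end. Because $H_v^4=0$, the term vanishes unless three edges leave each vertex outside $\Delta$. Each surviving term has degree $2^{n-3}$, since $X$ is a quadric. Thus $Y$ has length $2^{n-3}s(T)$.

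Now let the $\lambda_e$ be algebraically independent. Position $\Delta$ over the algebraic closure $k_0$ of the field generated by its squared sides. The other squared lengths define a polynomial map $\C^{3n-9}\to\C^{3n-9}$ over $k_0$, whose critical values lie in a proper subvariety defined over $k_0$. The prescribed values are algebraically independent over $k_0$, so they avoid this subvariety and $Y$ is reduced.
\end{proof}

In particular $s(T)$ does not depend on $\Delta$. Felsner and Zickfeld \cite{FZ} construct, for infinitely many $n$, spheres with $n$ vertices and $s(T)\ge2.37^n$. The graph of a sphere is minimally rigid in dimension $3$ \cite{gluck}, so we obtain the following.

\begin{cor}
For infinitely many $n$ there is a minimally rigid graph on $n$ vertices that has at least $4.74^n/8$ noncongruent realizations in $\C^3$ for generic edge lengths.
\end{cor}

\section{The Volume Polynomial}

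Our remaining goals are Theorems \ref{degree} and \ref{multiple}. The first requires knowing that the realizations counted by Theorem \ref{count} have different volumes. This has nothing to do with the genus, so in this section $T$ is any surface with $n$ vertices. A realization is \emph{generic} if its $3n$ coordinates are algebraically independent over $\Q$.

\begin{prop}\label{primitive}
Suppose the realizations having the same squared lengths as some generic realization form $N<\infty$ congruence classes. Then $V$ has degree $N$ over the field $\Q(\lambda)$.
\end{prop}

To prove this we study the algebraic set of isometric pairs,
$$
Z=\{(p,p')\in\C^{3n}\times\C^{3n}\mid\lambda(p)=\lambda(p')\}.
$$
It has symmetries that do not respect the equation $V(p)=V(p')$, and these prevent the equation from holding on a whole component unless it does so for the obvious reason.

\begin{lem}\label{component}
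Let $W$ be an irreducible component of $Z$ on which $V(p)=V(p')$ identically. If $(p,p')\in W$ and $p$ is nondegenerate, then $p'$ is congruent to $p$.
\end{lem}

\begin{proof}
In the coordinates $a=p-p'$ and $b=p+p'$, the equations of $Z$ are
\begin{equation}\label{pair}
(a_u-a_v)\cdot(b_u-b_v)=0 \qquad\text{for each edge } uv.
\end{equation}
Three kinds of transformation take $Z$ into itself. We may apply a motion to $p'$. We may replace $(a,b)$ by $(ta,b)$ for $t\in\C$. Finally, for $c\in\C^3$ put $\varphi_v=1+c\cdot a_v$. If no $\varphi_v$ is zero, we may substitute
$$
a_v\mapsto\frac{a_v}{\varphi_v},\qquad b_v\mapsto\frac{b_v+(a_v\cdot b_v)\,c}{\varphi_v},
$$
which divides the left side of \eqref{pair} by $\varphi_u\varphi_v$. In each case the parameter ranges over an irreducible variety and one of its values gives the identity. The set swept out by $W$ is therefore irreducible and contains $W$, so it equals $W$.

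By the second transformation, $V(b+ta)=V(b-ta)$ on $W$ for all $t$. The coefficient of $t^3$ shows that $V(a)=0$ on $W$. By the third, at every point of $W$ we have the identity
\begin{equation}\label{identity}
\sum_{uvw}\frac{\delta_{uvw}}{\varphi_u\varphi_v\varphi_w}=0,\qquad \delta_{uvw}=\det(a_u,a_v,a_w),
\end{equation}
of rational functions of $c$. By the first, this applies to $a=p-gp'$ for the given pair $(p,p')$ and every motion $g$.

For $g$ in a dense open set of motions, the $a_v$ are distinct and
\begin{equation}\label{general}
\delta_{uvw}\neq0 \quad\text{whenever $p_u,p_v,p_w$ are not collinear.}
\end{equation}
To see this, average over $g\in\SO_3(\R)$. The mean of the matrix $g$ is zero and $gx\times gx'=g(x\times x')$. Hence the means of $a_v-a_u$ and $(a_v-a_u)\times(a_w-a_u)$ are $p_v-p_u$ and $(p_v-p_u)\times(p_w-p_u)$. So a general rotation keeps distinct points distinct and noncollinear triples noncollinear, and a general translation then moves the planes of these triples off the origin. Fix such a $g$.

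Let $uv$ be an edge, with adjacent faces $uvw$ and $vuw'$. Call it \emph{bent} if $a_u,a_v,a_w,a_{w'}$ are not coplanar. The two faces contribute $\rho_{uv}/(\varphi_u\varphi_v)$ to \eqref{identity}, where
$$
\rho_{uv}=\frac{\delta_{uvw}}{\varphi_w}-\frac{\delta_{uvw'}}{\varphi_{w'}} .
$$
By \eqref{general}, the equations $\varphi_u=\varphi_v=0$ define a line $L$ on which $\varphi_w$ and $\varphi_{w'}$ are nonconstant. We claim that $\rho_{uv}$ vanishes on $L$ exactly when $uv$ is not bent. If it vanishes, then $\varphi_w$ and $\varphi_{w'}$ have a common zero $c\in L$, and the four points lie in the plane $1+c\cdot x=0$. Conversely, if $a_{w'}$ is an affine combination of $a_u,a_v,a_w$ in which $a_w$ has coefficient $\kappa$, then $\delta_{uvw'}=\kappa\delta_{uvw}$, and $\varphi_{w'}=\kappa\varphi_w$ on $L$.

Suppose that $uv$ is bent. Multiply \eqref{identity} by $\varphi_u$ and restrict to the plane $\varphi_u=0$. The points $a_z$ are distinct, so no other $\varphi_z$ vanishes identically there, and only the faces containing $u$ survive. Next multiply by $\varphi_v$ and restrict to $L$. A neighbor $z$ of $u$ has $\varphi_z=0$ on $L$ exactly when $a_z=a_u+t_z(a_v-a_u)$ for some $t_z$, necessarily nonzero. No face contains $u$ and two such neighbors. Summing over these neighbors, we get
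$$
\sum_z t_z^{-1}\rho_{uz}=0\quad\text{on } L .
$$
The term $z=v$ is nonzero. Hence there is a second bent edge $uz$ with $a_u,a_v,a_z$ collinear, and by \eqref{general} the points $p_u,p_v,p_z$ are collinear too. Repeating the argument at $z$, and so on, gives an infinite walk without backtracking that $p$ maps into a line. Such a walk contains a cycle, contrary to nondegeneracy. So no edge is bent, and by continuity this is true for every motion $g$.

Now choose a face $uvw$, and move $p'$ so that it agrees with $p$ on this face. Place the origin at $p_u$. Since $uv$ is never bent,
$$
\det(p_v-gp_v,\;p_w-gp_w,\;p_{w'}-gp'_{w'})=0\qquad\text{for all } g\in\SO_3(\C).
$$
Take $gx=x+\varepsilon\,\omega\times x+O(\varepsilon^2)$. The coefficient of $\varepsilon^2$ is
$$
\bigl(\omega\cdot(p_v\times p_w)\bigr)\bigl(\omega\cdot(p_{w'}-p'_{w'})\bigr).
$$
This vanishes for all $\omega$, and $p_v\times p_w\ne0$, so $p_{w'}=p'_{w'}$. Thus agreement on one face spreads to the adjacent faces, and from there to all of $T$.
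\end{proof}

With the lemma in hand we can prove Proposition \ref{primitive}.

\begin{proof}
Let $p^0$ be the generic realization and put $\lambda^0=\lambda(p^0)$. The realizations with squared lengths $\lambda^0$ form an algebraic set $\Phi$ defined over $\Q(\lambda^0)$. The faces have nonzero area, so the motions act freely on $\Phi$, and $\dim\Phi=6$. As $p^0\in\Phi$, the field $\Q(\lambda^0)$ has transcendence degree at least $3n-6$.

Automorphisms of $\C$ fixing $\lambda^0$ preserve $\Phi$. Hence all conjugates of $V(p^0)$ over $\Q(\lambda^0)$ belong to the finite set $V(\Phi)$. Conversely, clear denominators in the minimal polynomial of $V(p^0)$. The resulting relation holds at the generic point $p^0$, hence for all realizations, so every element of $V(\Phi)$ is a conjugate. The degree of $V$ is therefore the size of $V(\Phi)$.

It remains to show that $p,p'\in\Phi$ are congruent if $V(p)=V(p')$. After applying independent generic motions to $p$ and $p'$, we may assume that $p$ has transcendence degree $6$ over $\Q(\lambda^0)$ and that $(p,p')$ has transcendence degree $12$. Then $p$ is generic, hence nondegenerate, and $(p,p')$ has transcendence degree at least $3n+6$ over $\Q$.

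Let $W$ be a component of $Z$ through $(p,p')$. The fiber over $p$ of the first projection $W\to\C^{3n}$ is nonempty and lies in $\{p\}\times\Phi$, so $\dim W\le3n+6$. The closed subset of $W$ on which the two volumes agree is defined over $\overline{\Q}$ and contains $(p,p')$. It therefore has dimension at least $3n+6$, and so it is all of $W$. Now Lemma \ref{component} applies.
\end{proof}

Theorem \ref{degree} follows: for a sphere, the squared lengths of a generic realization are algebraically independent, so Theorem \ref{count} gives $N=2^{n-3}s(T)$.

In positive genus the $\lambda_e$ are dependent, but the degree of $V$ over $\Q(\lambda)$ still makes sense. If a $3$-cycle separates $T$ and does not bound a face, cut along it and close each side with a new face. Repeat until no such cycle remains.

\begin{cor}\label{genus}
Let $T_1,\dots,T_m$ be the resulting surfaces, and let $n_i$ be the number of vertices of $T_i$. The degree of $V$ over $\Q(\lambda)$ is $d_1\cdots d_m$, where $d_i=2^{n_i-3}s(T_i)$ if $T_i$ is a sphere and $d_i=2$ otherwise.
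\end{cor}

\begin{proof}
Realizations glue uniquely along triangles of nonzero area, so the number $N$ in Proposition \ref{primitive} is the product of the corresponding numbers for the $T_i$. Theorem \ref{count} handles the spheres.

Suppose $T_i$ has positive genus. A minimal separating set of vertices disconnects the link of each of its members, so if it had at most three members it would be a separating $3$-cycle that bounds no face. Hence the graph of $T_i$ is $4$-connected. By \cite{CJT}, a $4$-connected triangulation of a surface other than the sphere is generically globally rigid in $\R^3$, and by \cite{GT} generic global rigidity in $\R^3$ implies the same in $\C^3$. The only classes for $T_i$ are thus the given one and its mirror image.
\end{proof}

We turn finally to Theorem \ref{multiple}.

\begin{proof}
Suppose that $\partial F/\partial V\ne0$ at $(\lambda(p),V(p))$. By the implicit function theorem, two realizations near $p$ with the same squared lengths have the same volume.

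Let $y$ be an infinitesimal flex of $p$. Subtracting a trivial flex, we may assume that $y$ vanishes on one face. The pairs $(p+ty,p-ty)$ form a line in $Z$. Let $W$ be a component containing this line. The two volumes agree on a neighborhood of $(p,p)$ in $W$, and hence on all of $W$. For small $t\ne0$ the realization $p+ty$ is nondegenerate, so by Lemma \ref{component} it is congruent to $p-ty$. The two agree on a face, so they are equal. Thus $y=0$, and every infinitesimal flex of $p$ is trivial.
\end{proof}

\begin{remark}
For a sphere, Theorem \ref{multiple} holds as soon as one face $\Delta$ has nonzero area. Such a realization has a nontrivial infinitesimal flex exactly when the Jacobian determinant $J$ of the $3n-9$ equations of Section 3 vanishes. Since $J(Mp)=(\det M)^{n-3}J(p)$, each component of $\{J=0\}\subset\C^{3n}$ is invariant under all $M\in\mathrm{GL}_3(\C)$. Collinearity of three vertices has codimension two, and a general $M$ gives a noncollinear triangle nonzero area. So nondegenerate realizations are dense in $\{J=0\}$, and $\partial F/\partial V$ vanishes on the whole of it.
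\end{remark}

\begin{example*}
Let $T$ be the bipyramid with equator $v_1,\dots,v_k$ and poles $u,w$, and take $\Delta=uv_1v_k$. In the orientations counted by $s(T)$ no edge leaves $\Delta$. So the edges leaving $w$ go to $v_1$, to $v_k$, and to one further vertex $v_j$. The equatorial edges must then be directed away from $v_j$, which determines the orientation. Hence $s(T)=k-2$, and $S_T$ has degree $(k-2)2^{k-1}$. For $k=3$ the four roots are $\pm V_1\pm V_2$, where $V_1$ and $V_2$ are the volumes of the two tetrahedra. For $k=4$ we recover the degree $16$ of \cite{octahedron}, and the next values are $48$ and $128$.
\end{example*}

\begin{thebibliography}{99}

\bibitem{sabitov}
I.~Kh. Sabitov.
\newblock The volume as a metric invariant of polyhedra.
\newblock {\em Discrete Comput. Geom.}, 20:405--425, 1998.

\bibitem{gluck}
H.~Gluck.
\newblock Almost all simply connected closed surfaces are rigid.
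\newblock In {\em Geometric Topology}, Lecture Notes in Math. 438, pages 225--239. Springer, 1975.

\bibitem{canonical}
A.~V. Astrelin and I.~Kh. Sabitov.
\newblock A canonical polynomial for the volume of a polyhedron.
\newblock {\em Russian Math. Surveys}, 54, 1999.

\bibitem{FZ}
S.~Felsner and F.~Zickfeld.
\newblock On the number of planar orientations with prescribed degrees.
\newblock {\em Electron. J. Combin.}, 15:R77, 2008.

\bibitem{survey}
I.~Kh. Sabitov.
\newblock Algebraic methods for solution of polyhedra.
\newblock {\em Russian Math. Surveys}, 66:445--505, 2011.

\bibitem{octahedron}
A.~V. Astrelin and I.~Kh. Sabitov.
\newblock A minimal-degree polynomial for determining the volume of an octahedron from its metric.
\newblock {\em Russian Math. Surveys}, 50, 1995.

\bibitem{FP}
M.~Fedorchuk and I.~Pak.
\newblock Rigidity and polynomial invariants of convex polytopes.
\newblock {\em Duke Math. J.}, 129:371--404, 2005.

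\bibitem{BES}
E.~Bartzos, I.~Z. Emiris, and J.~Schicho.
\newblock On the multihomogeneous B\'ezout bound on the number of embeddings of minimally rigid graphs.
\newblock {\em Appl. Algebra Engrg. Comm. Comput.}, 31:325--357, 2020.

\bibitem{DNS}
S.~Dewar, A.~Nixon, and B.~Smith.
\newblock Preprint on realisation numbers of rigid graphs in arbitrary dimension.

\bibitem{GKT}
G.~Grasegger, C.~Koutschan, and E.~Tsigaridas.
\newblock Lower bounds on the number of realizations of rigid graphs.
\newblock {\em Exp. Math.}, 29:125--136, 2020.

\bibitem{AP}
A.~Abrams and J.~Pommersheim.
\newblock Integrality relations for polygonal dissections.
\newblock arXiv preprint, January 2023.

\bibitem{monsky}
P.~Monsky.
\newblock On dividing a square into triangles.
\newblock {\em Amer. Math. Monthly}, 77:161--164, 1970.

\bibitem{CSW}
R.~Connelly, I.~Sabitov, and A.~Walz.
\newblock The bellows conjecture.
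\newblock {\em Beitr\"age Algebra Geom.}, 38:1--10, 1997.

\bibitem{GGLS}
M.~Gallet, G.~Grasegger, J.~Legersk\'y, and J.~Schicho.
\newblock Zero-sum cycles in flexible polyhedra.
\newblock arXiv:2009.14041.

\bibitem{izmestiev}
I.~Izmestiev.
\newblock Projective background of the infinitesimal rigidity of frameworks.
\newblock {\em Geom. Dedicata}, 140:183--203, 2009.

\bibitem{AM}
M.~F. Atiyah and I.~G. Macdonald.
\newblock {\em Introduction to Commutative Algebra}.
\newblock Addison-Wesley, 1969.

\bibitem{fulton}
W.~Fulton.
\newblock {\em Intersection Theory}.
\newblock Springer, second edition, 1998.

\bibitem{CJT}
J.~Cruickshank, B.~Jackson, and S.~Tanigawa.
\newblock Global rigidity of triangulated manifolds.
\newblock {\em Adv. Math.}, 458, 2024.

\bibitem{GT}
S.~J. Gortler and D.~P. Thurston.
\newblock Generic global rigidity in complex and pseudo-Euclidean spaces.
\newblock In {\em Rigidity and Symmetry}, Fields Inst. Commun. 70. Springer, 2014.

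\end{thebibliography}

\end{document}
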